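\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\G}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\aut}{\operatorname{aut}}
\allowdisplaybreaks

\title{On the Exact Friendliness of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H^*(G)$ be the largest $H$ such that $G$ has an equipartition in which every vertex has at least $H$ more neighbors on its own side than across. Minzer, Sah, and Sawhney showed, subject to a numerical hypothesis, that $H^*(\G(n,1/2))=(0.1756\ldots+o(1))\sqrt n$ with high probability. We remove the hypothesis and determine the asymptotic law of $H^*(\G(n,1/2))$. It is concentrated on two explicit consecutive integers, and on one integer for almost all $n$. The two probabilities come from a Poisson law with log-normal intensity. We also find the leading order of $H^*(\G(n,p))$ whenever $np(1-p)=\omega(\log^2n)$, and prove the analogous statement for the Sherrington--Kirkpatrick model, which was conjectured by Dandi, Gamarnik, and Zdeborov\'a.
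\end{abstract}

\maketitle

\section{Introduction}

We study how strongly all vertices of a random graph can simultaneously prefer their own side of a bisection.

\begin{definition}
An \emph{equipartition} of a graph $G$ is an unordered partition of its vertices into two parts whose sizes differ by at most one. The \emph{friendliness} of a vertex is its number of neighbors in its own part minus its number of neighbors in the other part. An equipartition is \emph{$H$-friendly} if every vertex has friendliness at least $H$. Let $H^*(G)$ be the largest $H$ for which such an equipartition exists.
\end{definition}

Our constants are built from the standard normal density $\phi$ and distribution function $\Phi$.

\begin{definition}\label{def:const}
For $h\in\mathbb R$ let
\[\Sigma(h)=\log2+\max_{\alpha\in\mathbb R}\big(\log\Phi(\alpha-h)-\alpha^2/2\big).\]
Let $a$ be the maximizer, and put $t=a-h$ and $m=a(a+t)$. Then $a=\phi(t)/\Phi(t)$, $\Sigma'(h)=-a<0$, and $m=-(\log\Phi)''(t)\in(0,1)$. Let $h_*$ be the unique zero of $\Sigma$. For $h$ near $h_*$ and $\iota\in\{0,1\}$ put
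\begin{align*}
\varsigma^2&=-\log(1-m)-\tfrac12\log\big((1+m)^2-4a^2\big)-a^2(1+h^2),\\
C_\iota&=2^{\iota-1}\sqrt{\frac2{\pi(1+m)}}\exp\Big(\frac{at(11+t^2)+a^2(4-7t^2)}{12}-\frac{\iota m}2\Big).
\end{align*}
\end{definition}

\begin{remark}
We have $h_*\approx0.3513$, and at this point $a\approx0.6296$ and $\varsigma^2\approx0.464$. The constant $\gamma_{\mathrm{crit}}$ of \cite[Definition~1.2]{MSS} is $h_*/\sqrt2$.
\end{remark}

Minzer, Sah, and Sawhney \cite{MSS} proved that $H^*(\G(n,1/2))=(h_*/2+o(1))\sqrt n$ with high probability, assuming a numerical hypothesis which they checked by computer. Our main theorem needs no hypothesis and determines the distribution itself. Throughout, $\iota\in\{0,1\}$ is the parity of $n$ and $Z$ is a standard Gaussian.

\begin{theorem}\label{thm:main}
Evaluate $a,\varsigma,C_\iota$ at $h_*$, and let
\[\xi_n=\frac{h_*}2\sqrt n-\frac{\log n}{4a\sqrt n},\qquad\Lambda=\exp(\varsigma Z-\varsigma^2/2).\]
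If $G\sim\G(n,1/2)$ then, uniformly in integers $H$,
\[\P[H^*(G)\ge H]=1-\E\exp\big(-C_\iota\Lambda e^{2a\sqrt n(\xi_n-H)}\big)+o(1).\]
\end{theorem}

Thus with high probability $H^*(G)$ is $\lfloor\xi_n+1/2\rfloor$ or $\lfloor\xi_n+1/2\rfloor-1$. It equals $\lfloor\xi_n\rfloor$ with high probability along any sequence with $\sqrt n\operatorname{dist}(\xi_n,\mathbb Z)\to\infty$. Since $\xi_{n+1}-\xi_n\asymp n^{-1/2}$, such a sequence can have density one, while two values are needed for infinitely many $n$. We deduce Theorem~\ref{thm:main} from a limit law for the number of solutions.

\begin{theorem}\label{thm:count}
Let $H=(h_*/2+o(1))\sqrt n$ be an integer and let $X$ count the $H$-friendly equipartitions of $\G(n,1/2)$. If $\E X\to\infty$ then $X/\E X$ converges in law to $\Lambda$. If $\E X\to\mu_0\in(0,\infty)$ then $X$ converges in law to a Poisson variable with random mean $\mu_0\Lambda$.
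\end{theorem}

The leading order extends to other densities and other disorder. Let $\Omega=\{\sigma\in\{\pm1\}^n:\sum_v\sigma_v=\iota\}$. Given a symmetric matrix $W$ with zero diagonal, put $x_v(\sigma)=\sigma_v\sum_uW_{uv}\sigma_u$. Call $W$ \emph{$d$-bounded} if its entries above the diagonal are i.i.d.\ with mean $0$, variance $1/n$, and absolute value at most $d^{-1/2}$.

\begin{theorem}\label{thm:univ}
Suppose that $W$ is $d$-bounded with $d=\omega(\log^2n)$, or has i.i.d.\ $\mc N(0,1/n)$ entries above the diagonal. Then $\max_\sigma\min_vx_v(\sigma)\to h_*$ in probability, whether $\sigma$ ranges over $\Omega$ or over $\{\pm1\}^n$. In particular, if $np(1-p)=\omega(\log^2n)$ then with high probability
\[H^*(\G(n,p))=(h_*+o(1))\sqrt{np(1-p)}.\]
\end{theorem}

Two limitations should be stated. We obtain the exact law only for $p=1/2$. Also, Theorem~\ref{thm:univ} leaves open the range where $np(1-p)$ has order between $\log n$ and $\log^2n$. Its conclusion fails when $1\le np\le(1-\eps)\log n$, because of isolated vertices.

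\subsection{Background on friendly bisections}
F\"uredi conjectured that $\G(n,1/2)$ has an equipartition in which all but $o(n)$ vertices have nonnegative friendliness. This was proved by Ferber, Kwan, Narayanan, Sah, and Sawhney \cite{FKNSS}. The constant $h_*$ appears in the physics literature in work of Treves and Amit \cite{TA} and of Behrens, Arpino, Kivva, and Zdeborov\'a \cite{BAKZ}.

The closest work to ours is \cite{MSS}, which treats all vertices in $\G(n,1/2)$, and the work of Dandi, Gamarnik, and Zdeborov\'a \cite{DGZ}. The latter finds the threshold $h_*$ for sparse graphs, dense graphs, and spin glasses when $o(n)$ vertices may be exceptional, again under numerical assumptions. It conjectures that no exceptions are needed in the Sherrington--Kirkpatrick model, which is the Gaussian case of Theorem~\ref{thm:univ}. For first moment bounds in more general spin glasses see \cite{MWu}, and for the hardness of finding such states see \cite{HS}.

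Anastos, Cooley, Kang, and Kwan \cite{ACKK} conjectured that $\G(n,p)$ has a $0$-friendly equipartition whenever $(1-p)n-\log n\to\infty$, and an unfriendly one for every $p$. Applying Theorem~\ref{thm:univ} to $W$ and $-W$ confirms both statements when $np(1-p)=\omega(\log^2n)$.

\subsection{Discussion of techniques}
\subsubsection{The limit law}
In \cite{MSS} the moments are computed up to constant factors, and an isoperimetric inequality raises the probability of success at a cost of $o(\sqrt n)$ in $H$. We compute the constants and use small subgraph conditioning \cite{RW} instead, in the dense form of \cite{ALR,ALS}. Signed cycle counts account for only part of the variance. The friendliness of a vertex has the same parity as its degree, and the rest of the variance comes from the number of vertices of odd degree. When $\E X$ is bounded, we hide a matching of order $\sqrt n$ pairs and show that revealing it thins the candidate solutions independently. Sah and Sawhney \cite{SS} used a related thinning for the symmetric perceptron.

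\subsubsection{The moment computations}
Multiplying the $\pm1$ adjacency matrix by $\sigma_u\sigma_v$ turns friendliness into a minimum degree condition. The first moment is therefore close to a result of McKay, Wanless, and Wormald \cite{MWW}, and the second involves only three independent degree sequences. We adapt the integral of McKay and Wormald \cite{MW} so that it also detects cycles. The resulting optimization problem is the one in \cite{MSS}, and as in \cite{GL,MSS} we use its log-concavity. Tangent lines at two suitable points reduce it to estimates that can be checked by hand.

\subsubsection{Rounding}
As in \cite{DGZ}, Lindeberg's method transfers approximate solutions between models. We show that exponentially many approximate solutions force an exact one, by repeatedly resampling the rows of the violated vertices. The estimate for a single row is in the spirit of the perceptron estimates of \cite{Tal,Xu,NS}.

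\subsection{Notation}
We write whp for ``with probability $1-o(1)$'', and $f\lesssim g$ for $f=O(g)$. Subscripts show what implied constants may depend on. The density of $\mc N(0,s)$ is $\phi_s$, and $\Delta=2/\sqrt n$.

\subsection{Organization of the paper}
Section~\ref{sec:round} contains the rounding argument. Section~\ref{sec:setup} states three lemmas about $\G(n,1/2)$ and deduces the theorems from them. Section~\ref{sec:llt} gives a local limit theorem, and the lemmas are proved in Sections~\ref{sec:atyp} and~\ref{sec:moments}. Appendix~\ref{app} proves the inequality that replaces the numerical hypothesis.

\section{Exact Solutions via Rounding}\label{sec:round}

In this section $W$ is $d$-bounded with $d=\omega(\log^2n)$. Necessarily $d\le n$. Let $\mc N(s,h)$ be the number of $\sigma\in\Omega$ for which at most $s$ vertices have $x_v(\sigma)<h$.

\begin{proposition}\label{prop:round}
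For all $\delta,\eta>0$ there is $\eps>0$ with the following property. For each fixed $h\le1$, whp $\mc N(\eps n,h)\ge e^{\delta n}$ implies $\mc N(0,h-\eta)\ge e^{\delta n/2}$.
\end{proposition}

We begin with two standard estimates.

\begin{lemma}\label{lem:tools}
Let $f$ be a function of $r$ independent entries of $W$.
\begin{enumerate}
\item[(a)] If $f$ is $1$-Lipschitz in each entry, then for $\theta\ge0$,
\[\log\E e^{\theta(f-\E f)}\le\frac{rd}{4n}\big(e^{2\theta/\sqrt d}-1-2\theta/\sqrt d\big).\]
Hence for $L\ge1$ we have $|f-\E f|\lesssim\sqrt{rL/n}+L/\sqrt d$ with probability at least $1-2e^{-L}$.
\item[(b)] If the third derivative of $f$ in each entry is at most $B$ in absolute value, then replacing the entries by $\mc N(0,1/n)$ variables changes $\E f$ by $O(Br/(n\sqrt d))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Doob martingale of $f$ has increments bounded by $2/\sqrt d$, with conditional variance at most $1/n$. Bennett's bound for each increment gives (a). For (b), replace the entries one at a time and Taylor expand. Both laws have third absolute moment $O(1/(n\sqrt d))$.
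\end{proof}

\begin{lemma}\label{lem:row}
Fix $\delta>0$ and let $1\le L\le\log(en)$. Let $\mc T\subseteq\{\pm1\}^r$ with $r\le n$ and $|\mc T|\ge e^{\delta n}$, and let $w$ be a vector of $r$ independent entries of $W$. For large $n$, with probability at least $1-e^{-30L}$, at least $e^{-O_\delta(L)}|\mc T|$ elements $\sigma\in\mc T$ satisfy $\langle w,\sigma\rangle\ge1$.
\end{lemma}
\begin{proof}
Choose $\delta'>0$ so that Hamming balls of radius $\delta'n$ have at most $e^{\delta n/2}$ points. Let $k=\lceil e^{CL}\rceil$ with $C=C(\delta)$ large. Greedily cover at least half of $\mc T$ by disjoint $\delta'n$-separated sets of size $k$. This is possible since $k=n^{O_\delta(1)}$.

Fix one such set $T$. If $w$ were Gaussian, Sudakov's minoration would give $\E\max_{\sigma\in T}\langle w,\sigma\rangle\gtrsim\sqrt{\delta'\log k}$. The function $\kappa^{-1}\log\sum_{\sigma\in T}e^{\kappa\langle w,\sigma\rangle}$ is within $\kappa^{-1}\log k$ of the maximum and has third derivatives $O(\kappa^2)$. Take $\kappa$ to be a large multiple of $\sqrt{\log k/\delta'}$. Then $\kappa^2=o(\sqrt d)$, so by Lemma~\ref{lem:tools}(b) the same lower bound holds for our $w$, with a smaller constant.

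For $C$ large, Lemma~\ref{lem:tools}(a) now shows that the maximum is at least $1$ with probability $1-2e^{-32L}$. By Markov's inequality, with probability at least $1-4e^{-32L}$ this happens for half of the sets. That gives $|\mc T|/(4k)$ elements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Implied constants may depend on $\delta$ but not on $\eps$. For an integer $1\le s\le\eps n$ put $L=\log(en/s)$ and, with $C$ a large constant,
\[r_s=\begin{cases}C\big(\sqrt{sL/n}+L/\sqrt d\big)&\text{if }s>n/d^2,\\C/\sqrt d&\text{if }s\le n/d^2.\end{cases}\]
We claim that for each $s$ and each $h'\le1$, with probability $1-O(e^{-sL})$,
\begin{equation}\label{eq:halve}
\mc N(s,h')\ge e^{\delta n/2}\quad\Longrightarrow\quad\mc N(\lfloor s/2\rfloor,h'-2r_s)\ge e^{-O(sL)}\mc N(s,h').
\end{equation}
To deduce the proposition, iterate along $s=\lfloor\eps n2^{-j}\rfloor$. Since $sL\ge\log n$, all steps succeed whp. The total loss in $\log\mc N$ is $O(\eps n\log(1/\eps))$. The total loss in the level is
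\[O\big(\sqrt{\eps\log(1/\eps)}+(\log^2d+\log n)/\sqrt d\big).\]
Both are small enough when $\eps$ is small and $n$ is large.

There are at most $e^{2sL}$ pairs $(S,\pi)$ with $S\subseteq[n]$, $|S|=s$, and $\pi\in\{\pm1\}^S$. Say that $(S,\pi)$ \emph{disturbs} $v\in[n]$ if $|\sum_{u\in S}W_{uv}\pi_u|>r_s$. Suppose that it disturbs a set $T$ of $k=\lfloor s/6\rfloor+1$ vertices. Then for some $\pi'\in\{\pm1\}^T$,
\[\frac12\sum_{v\in T}\sum_{u\in S}\pi'_v\pi_uW_{uv}>\frac{kr_s}2.\]
The left side is centered and $1$-Lipschitz in at most $sk$ entries. By Lemma~\ref{lem:tools}(a) this event has probability $O(e^{-5sL})$. For $s>n/d^2$ use the tail bound. For $s\le n/d^2$ take $\theta=\frac14\sqrt d\log(n/s)$, for which the logarithm of the moment generating function is at most $k$. There are at most $e^{4sL}$ choices of $(S,\pi,T,\pi')$. So we may assume that no pair disturbs more than $s/6$ vertices.

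Let $\mc T(S,\pi)$ consist of the $\sigma\in\Omega$ with $\sigma|_S=\pi$ such that all but at most $s/6$ vertices $v\notin S$ satisfy $\sigma_v\sum_{u\notin S}W_{uv}\sigma_u\ge h'-r_s$. Every $\sigma$ counted by $\mc N(s,h')$ lies in one of these families: let $S$ contain its violated vertices. So some family has size at least $e^{-2sL}\mc N(s,h')$, which exceeds $e^{\delta n/3}$ under the hypothesis of \eqref{eq:halve}.

The family $\mc T(S,\pi)$ is independent of the entries between $S$ and its complement. If it has size at least $e^{\delta n/3}$, reveal these entries one vertex $v\in S$ at a time. If an $e^{-O(L)}$ fraction of the current family, as in Lemma~\ref{lem:row} with $\delta/4$, satisfies $\sigma_v\sum_{u\notin S}W_{uv}\sigma_u\ge1$, pass to that subfamily. Otherwise keep the family and say that $v$ \emph{fails}. For small $\eps$ the size stays above $e^{\delta n/4}$, so each vertex fails with conditional probability at most $e^{-30L}$. More than $s/6$ vertices fail with probability at most $2^se^{-5sL}$. By a union bound we may assume that this happens for no $(S,\pi)$.

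Each member of the final family has $x_v(\sigma)\ge h'-2r_s$, except at the vertices exempted in the definition of $\mc T(S,\pi)$, the disturbed vertices, and the failed vertices. There are at most $s/6$ of each kind, which proves \eqref{eq:halve}.
\end{proof}

\section{Setup and Reduction to Moment Estimates}\label{sec:setup}

Let $G\sim\G(n,1/2)$. Put $J_{uv}=1$ for edges and $J_{uv}=-1$ for non-edges, and take $W=J/\sqrt n$. For each $\sigma\in\Omega$ the signs $J^\sigma_{uv}=\sigma_u\sigma_vJ_{uv}$ are again independent and uniform. If $f_v(\sigma)$ denotes friendliness, then
\begin{equation}\label{eq:field}
\sqrt n\,x_v(\sigma)=\sum_{u\ne v}J^\sigma_{uv}=2f_v(\sigma)+1-\iota\sigma_v.
\end{equation}

\begin{definition}
Let $H$ be an integer and $h=2H/\sqrt n$. For $U\subseteq[n]$ let $\mc E_{\sigma,U}$ be the event that $f_v(\sigma)\ge H-\one_{v\in U}$ for all $v$. Let $\mc E'_{\sigma,U}$ require in addition that $\max_vx_v(\sigma)\le\log n$. We omit $U$ when it is empty. Put
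\[X=\sum_\sigma\one_{\mc E_\sigma},\qquad X'=\sum_\sigma\one_{\mc E'_\sigma},\qquad\mu=\E X.\]
Here and below such sums have one term for each equipartition. The \emph{overlap} of $\sigma$ and $\tau$ is $q=\langle\sigma,\tau\rangle/n$.
\end{definition}

Evaluate the constants of Definition~\ref{def:const} at $h$, and put $c_k=2\operatorname{Re}(a+i\sqrt{at})^k$. Then $c_1=2a$, $c_2=2ah$, and $|a+i\sqrt{at}|^2=m$. Summing logarithmic series gives
\begin{equation}\label{eq:variance}
\sum_{k\ge1}\frac{c_k^2}{2k}=-\frac12\log\big[(1-m)^2((1+m)^2-4a^2)\big],\qquad\varsigma^2=a^2+\sum_{k\ge3}\frac{c_k^2}{2k}.
\end{equation}
Let $\Gamma$ range over isomorphism types of vertex-disjoint unions of cycles, including the empty one. Write $|\Gamma|$ for the number of edges and $c_\Gamma$ for the product of $c_k$ over the cycle lengths $k$. With $J_{\Gamma'}=\prod_{e\in\Gamma'}J_e$, define
\[S_\Gamma=n^{-|\Gamma|/2}\sum_{\Gamma'\subseteq K_n,\ \Gamma'\cong\Gamma}J_{\Gamma'},\qquad N=n^{-1/2}\sum_v(-1)^{\deg v-H}.\]

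In the next three lemmas $\delta_0,\eps_0$ are small absolute constants, $|h-h_*|\le\eps_0$, and $|U|\le K\sqrt n$ with $K$ fixed.

\begin{lemma}\label{lem:atyp}
We have
\[\P\big[\max_vx_v(\sigma)>\log n-1\bigm|\mc E_{\sigma,U}\big]\le n^{-\omega(1)},\qquad\sum_{\tau\ne\sigma:\,|q|>1-\delta_0}\P[\mc E_{\tau,U}\mid\mc E_{\sigma,U}]\le e^{-\Omega(n)}.\]
\end{lemma}

\begin{lemma}\label{lem:first}
We have $\mu\sim\E X'\sim C_\iota n^{-1/2}e^{n\Sigma(h)}$ and $\P[\mc E_{\sigma,U}]\lesssim_K\P[\mc E_\sigma]$. Given $\mc E_\sigma$, whp $\Omega(\sqrt n)$ vertices have $f_v(\sigma)=H$. For fixed $\Gamma$ and fixed bounded continuous $g$,
\[\E[X'g(N)S_\Gamma]=\mu\Big(\E g(Z+a)\,\frac{c_\Gamma}{\aut\Gamma}+o(1)\Big).\]
\end{lemma}

\begin{lemma}\label{lem:second}
We have $\E[X'(X'-1)]\le(e^{\varsigma^2}+o(1))\mu^2+e^{-\Omega(n)}\mu$. Moreover, for any vertices $v,v'$, possibly equal,
\begin{equation}\label{eq:marked}
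\sum_{\sigma,\tau:\,|q|\le1-\delta_0}\P\big[\mc E'_{\sigma,U},\ \mc E'_{\tau,U},\ f_v(\sigma)\le H,\ f_{v'}(\tau)\le H\big]\lesssim_K\mu^2/n.
\end{equation}
\end{lemma}

We now deduce the three theorems.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The $S_\Gamma$ are orthogonal, and $\E S_\Gamma^2\to1/\aut\Gamma$. We use the following case of a theorem of Janson \cite{Jan}. Jointly and with all moments, the variables $S_\Gamma$ for single $k$-cycles converge to independent $Z_k\sim\mc N(0,1/(2k))$. If $\Gamma$ has $j_k$ cycles of length $k$, then $S_\Gamma$ converges at the same time to the Wick product $\prod_k{:}Z_k^{j_k}{:}/j_k!$.

Even after conditioning on boundedly many edges, the degree parities are uniform subject to having even sum. So $N$ converges to a standard Gaussian, and its mixed moments with the $S_\Gamma$ factor. Define
\[\Lambda_j=\min(e^{aN-a^2/2},j)\sum_{|\Gamma|\le j}c_\Gamma S_\Gamma.\]
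Let $n\to\infty$ and then $j\to\infty$. By \eqref{eq:variance}, $\Lambda_j$ converges in law to
\[\exp\Big(aZ-\frac{a^2}2+\sum_{k\ge3}\Big(c_kZ_k-\frac{c_k^2}{4k}\Big)\Big)\overset d=\Lambda.\]
Since $\sum_\Gamma c_\Gamma^2/\aut\Gamma=e^{\varsigma^2-a^2}$, Lemma~\ref{lem:first} gives, in the same iterated limit,
\begin{equation}\label{eq:proj}
\E\Lambda_j^2\to e^{\varsigma^2},\qquad\E[X'\Lambda_j]/\mu\to e^{\varsigma^2}.
\end{equation}
If $\mu\to\infty$, then Lemma~\ref{lem:second} and \eqref{eq:proj} show that $\|X'/\mu-\Lambda_j\|_2\to0$. As $\E[X-X']=o(\mu)$, the first assertion follows.

Now suppose $\mu\to\mu_0$. Fix a large $K$ and a matching $\mc M$ of $\lfloor K\sqrt n/2\rfloor$ pairs, with vertex set $U$. Let $\mc F$ be generated by the signs outside $\mc M$, and put $p_\sigma=\P[\mc E_\sigma\mid\mc F]$ and $M=\sum_\sigma p_\sigma$. Call $\sigma$ a \emph{candidate} if $p_\sigma>0$. For a candidate, $\mc E_\sigma$ says that $J^\sigma_e=1$ for all $e$ in an $\mc F$-measurable set $D_\sigma\subseteq\mc M$. Thus $p_\sigma=2^{-|D_\sigma|}$. Whatever the signs on $\mc M$, a candidate satisfies $\mc E_{\sigma,U}$, and each $e\in D_\sigma$ has an endpoint with $f_v(\sigma)\le H$.

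Let $\mc G\in\mc F$ be the event that the sets $D_\sigma$ are pairwise disjoint and that every candidate has $\max_vx_v(\sigma)\le\log n$ for all signs on $\mc M$. Lemmas~\ref{lem:atyp} and~\ref{lem:first}, and \eqref{eq:marked} summed over $4|\mc M|$ choices of $(v,v')$, give $\P[\mc G]=1-o(1)$. On $\mc G$ we have $X=X'$, and given $\mc F$ this is a sum of independent Bernoulli variables. By Le Cam's inequality its conditional law is within $\sum_\sigma p_\sigma^2$ of $\operatorname{Poisson}(M)$ in total variation.

We claim that
\begin{equation}\label{eq:thin}
\E\sum_\sigma p_\sigma^2=\mu\,\E[2^{-|D_\sigma|}\mid\mc E_\sigma]\le O(1/K)+o(1).
\end{equation}
By symmetry we may choose $\mc M$ uniformly at random. Given $\mc E_\sigma$, whp $\Omega(\sqrt n)$ vertices have $f_v(\sigma)=H$, and each lies in at least $n/2$ pairs with $J^\sigma_e=1$. Any such pair in $\mc M$ belongs to $D_\sigma$. These pairs form an $\Omega(n^{-1/2})$ fraction of all pairs. By Chebyshev's inequality $\mc M$ contains $\Omega(K)$ of them with probability $1-O(1/K)-o(1)$, which proves \eqref{eq:thin}.

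It remains to identify $M$. Conditional independence gives
\[\E[M^2\one_{\mc G}]=\E\Big[\one_{\mc G}\Big(X'(X'-1)+\sum_\sigma p_\sigma^2\Big)\Big]\le e^{\varsigma^2}\mu^2+O(1/K)+o(1).\]
Resampling $\mc M$ changes $N$ and each $S_\Gamma$ by $o(1)$ in $L^2$, so $\|\Lambda_j-\E[\Lambda_j\mid\mc F]\|_2=o(1)$. As $\|X'\|_2$ and $\|\Lambda_j\|_4$ are bounded, it follows that
\[\E[M\one_{\mc G}\Lambda_j]=\E[X'\one_{\mc G}\Lambda_j]+o(1)=\E[X'\Lambda_j]+o(1).\]
By \eqref{eq:proj}, $\|M\one_{\mc G}-\mu\Lambda_j\|_2\to0$ when $n\to\infty$ and then $j,K\to\infty$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to subsequences, assume that $\iota$ is constant and that $\sqrt n(\xi_n-H)$ converges in $[-\infty,\infty]$. By monotonicity in $H$ we may assume $|H-\xi_n|\le2$. Lemma~\ref{lem:first} and Taylor's theorem give
\[\mu\sim C_\iota\exp\big(2a\sqrt n(\xi_n-H)+O((\xi_n-H)^2)\big),\]
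with constants evaluated at $h_*$. If $\mu\to0$ apply Markov's inequality. Otherwise apply Theorem~\ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Gaussian entries whp agree with their truncations at $n^{-1/2}\log n$, so after rescaling by $1+o(1)$ we may assume that $W$ is $d$-bounded. Given $h$ and $\eta,\beta>0$, let $\varphi$ be smooth and nonincreasing, equal to $\beta$ on $(-\infty,h-\eta]$ and to $0$ on $[h,\infty)$. Put
\[\mathsf F=\log\sum_\sigma\exp\Big(-\sum_v\varphi(x_v(\sigma))\Big),\]
with the range of $\sigma$ specified below. Its first three derivatives in each entry are $O_\varphi(1)$. By Lemma~\ref{lem:tools}, $\mathsf F=\E\mathsf F+o(n)$ whp, and $\E\mathsf F$ is within $o(n)$ of its value for Gaussian entries.

For the upper bound, let $\sigma$ range over $\{\pm1\}^n$ and take $h-\eta>h_*$. For Gaussian entries $x(\sigma)$ has covariance $(1-2/n)I+\one\one^{\mathsf T}/n$. Hence
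\[\E e^{\mathsf F}\le2^n\int\phi_{1/n}(\alpha)\Big(\Phi\Big(\frac{\alpha-h+\eta}{\sqrt{1-2/n}}\Big)+e^{-\beta}\Big)^nd\alpha\le e^{-\Omega(n)}\]
when $\beta$ is large, since $\Sigma(h-\eta)<0$. By Jensen's inequality and the comparison above, $\mathsf F<0$ whp for our $W$. So no $\sigma$ has $\min_vx_v(\sigma)\ge h$.

For the lower bound, let $\sigma$ range over $\Omega$ and fix $h\in(h_*-\eps_0,h_*)$. Take $\eps$ from Proposition~\ref{prop:round} with $\delta=\Sigma(h)/2$, and let $\beta=1/\eps$. For the matrix $J/\sqrt n$, apply Lemmas~\ref{lem:first} and~\ref{lem:second} with $H=\lceil h\sqrt n/2\rceil$. The Paley--Zygmund inequality gives $\mathsf F\ge n\Sigma(h)-o(n)$ with probability $\Omega(1)$. By concentration and comparison, the same bound holds whp for our $W$. Since $e^{\mathsf F}\le\mc N(\eps n,h-\eta)+2^ne^{-n}$, Proposition~\ref{prop:round} yields $\mc N(0,h-2\eta)>0$ whp.

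Finally, for $\G(n,p)$ with adjacency matrix $A$, take $d=np(1-p)$ and $W_{uv}=(A_{uv}-p)/\sqrt d$. On $\Omega$ the friendliness of $v$ is $\sqrt d\,x_v(\sigma)+O(1)$.
\end{proof}

\section{A Local Limit Theorem for Degrees}\label{sec:llt}

Fix $\delta>0$. Let $\mathsf K$ be a graph on at most $n$ vertices which is either complete of order at least $\delta n$, or complete bipartite with both sides of size at least $\delta n$. Give its edges independent uniform signs $J_e$ and put $\mathbf x_v=n^{-1/2}\sum_{e\ni v}J_e$.

Let $Q$ be the covariance matrix of $\mathbf x$, let $V$ be its image, and let $Q^{-1}$ be the inverse on $V$. The matrix $Q^{-1}$ is a bounded diagonal matrix plus one with entries $O(1/n)$. The vector $\mathbf x$ lies in a coset $\mc L$ of the lattice of vectors $\Delta k$, $k$ integral, where $\sum_vk_v$ is even in the complete case and the two sides have equal sums in the bipartite case. Let $\nu$ be the density of $\mc N(0,Q)$ on $V$, multiplied by the covolume of this lattice.

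The case $\Gamma=\emptyset$ below is a form of the enumeration formulas of \cite{MW,CGM}, whose method we follow.

\begin{lemma}\label{lem:llt}
Let $x\in\mc L$ with $\|x\|_\infty\le\log n$. Put $\lambda=Q^{-1}x$ and $z=\lambda+i\theta$, where $\theta\sim\mc N(0,Q^{-1})$, and let
\[R(x)=-\frac1{12n^2}\sum_{uv\in\mathsf K}\E_\theta(z_u+z_v)^4.\]
Then $R(x)\le O(1)$, and for every set $\Gamma$ of boundedly many edges,
\[\E[J_\Gamma\one_{\mathbf x=x}]=n^{-|\Gamma|/2}\nu(x)e^{R(x)}\Big(\E_\theta\prod_{uv\in\Gamma}(z_u+z_v)+O(n^{-1/4})\Big).\]
\end{lemma}
\begin{proof}
We have $\|\lambda\|_\infty=O(\log n)$, so $|R|=O(\log^4n)$. The upper bound on $R$ follows from $\E(b+i\sqrt sZ)^4=b^4-6b^2s+3s^2\ge-6s^2$.

Put $y_{uv}=(z_u+z_v)/\sqrt n$. By Fourier inversion, $\E[J_\Gamma\one_{\mathbf x=x}]$ is the average of
\begin{equation}\label{eq:integrand}
e^{-\langle z,x\rangle}\prod_{e\notin\Gamma}\cosh y_e\prod_{e\in\Gamma}\sinh y_e
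\end{equation}
over $\theta$ in the torus dual to the lattice. On the box $\mc B=\{\theta\in V:\|\theta\|_\infty\le n^{1/20}\}$, Taylor expansion shows that \eqref{eq:integrand} equals
\[(1+O(n^{-7/10}))\,e^{-\langle\lambda,x\rangle/2-\langle\theta,Q\theta\rangle/2}\,e^{T(\theta)}\prod_{e\in\Gamma}y_e,\qquad T=-\frac1{12}\sum_ey_e^4.\]
The function $T$ is $O(n^{-7/20})$-Lipschitz on $\mc B$, and $\mc B$ has Gaussian measure $1-\exp(-\Omega(n^{1/10}))$. Extend $T$ by nearest-point projection onto $\mc B$. Gaussian concentration gives $\|e^{T-R}-1\|_2=O(n^{-7/20})$. By Cauchy--Schwarz, the box contributes the stated expression.

It remains to bound the contribution from outside $\mc B$. Let $\vartheta=\Delta\theta$, which we may take uniform with coordinates in $\mathbb R/2\pi\mathbb Z$. The point of the torus is unchanged if we add $\pi$ to all coordinates in the complete case, or add $c$ on one side and $-c$ on the other in the bipartite case. Since $|\cosh y|^2=\cosh^2(\operatorname{Re}y)-\sin^2(\operatorname{Im}y)$, the modulus of \eqref{eq:integrand} is
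\[O\big(e^{-\langle\lambda,x\rangle/2-(1-\eta)D/4}\big),\qquad D=\sum_{uv\in\mathsf K}(1-\cos(\vartheta_u+\vartheta_v)),\quad\eta=O(\log^2n/n).\]
As $\nu(0)=e^{-O(n\log n)}$, the region $D>n\log^2n$ is negligible. Suppose that $D\le n\log^2n$.

If $\mathsf K$ is complete of order $n_1$, shift so that $D_1=\sum_v(1-\cos\vartheta_v)\le n_1$. Then $D\ge(n_1-2)D_1-D_1^2/2$. If $\mathsf K$ has sides of sizes $n_1,n_2$, shift so that the sum of $e^{i\vartheta_v}$ over the first side is real and nonnegative. With $D_1,D_2$ the sums of $1-\cos\vartheta_v$ over the two sides, we have $D_1\le n_1$ and $D=n_2D_1+n_1D_2-D_1D_2$. In both cases $D_j=O(\log^2n)$, and therefore
\[D\ge\sum_v\deg(v)(1-\cos\vartheta_v)-O(\log^4n).\]
This survives rounding $c$ to a multiple of $2\pi n^{-3}$, so at most $n^3$ shifts are needed. Outside $\mc B$, some shifted coordinate has $|\vartheta_v|\gtrsim n^{-9/20}$. Finally,
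\[\frac1{2\pi}\int_{-\pi}^\pi e^{-(1-\eta)\deg(v)(1-\cos\vartheta)/4}\,d\vartheta=\Big(1+O\Big(\frac{\log^2n}n\Big)\Big)\sqrt{\frac2{\pi\deg v}},\]
and the product of these square roots is $n^{O(1)}\nu(0)$. The large coordinate gains a factor $\exp(-\Omega(n^{1/10}))$. So the total contribution is $\nu(x)\exp(-\Omega(n^{1/10}))$, which is negligible.
\end{proof}

\section{Eliminating Large Fields and Nearby Solutions}\label{sec:atyp}

The event $\mc E_{\sigma,U}$ is increasing in the signs $J^\sigma$. The first half of the following proof adapts the treatment of critical vertices in \cite[Section~5]{MSS}.

\begin{proof}[Proof of Lemma~\ref{lem:atyp}]
Condition on $\mc E_{\sigma,U}$, and call a vertex \emph{tight} if its constraint holds with equality. Let $T$ be a set of $k=\lfloor\sqrt n\rfloor$ vertices and let $v\in T$. Reveal all signs except those from $v$ to $[n]\setminus T$. This determines which other vertices of $T$ are tight. The hidden signs are uniform on an up-set, and $v$ is tight on one level of the cube, within $O(\sqrt n)$ of the middle. The density of an up-set is nondecreasing in the level. So each of the next $k$ levels has probability at least a constant times that of the tight level, and $v$ is tight with probability $O(n^{-1/2})$.

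It follows that all of $T$ is tight with probability at most $(C/\sqrt n)^k$. Counting tight $k$-sets and applying Markov's inequality, we find that there are $O(\sqrt n)$ tight vertices with probability at least $1-2^{-k}$.

Next fix $v$ and reveal all signs not at $v$. Any sign $J^\sigma_{uv}$ that the constraint at $u$ forces to be $+1$ makes $u$ tight, so we may assume that $O(\sqrt n)$ signs are forced. The others are independent signs conditioned on the constraint at $v$, which has probability $\Omega(1)$. Hoeffding's inequality gives the first assertion.

For the second, let $A$ be the smaller of the sets where $\sigma$ and $\tau$ agree and disagree, so that $1\le|A|\le\delta_0n$. If both events hold then, for $v\in A$,
\[\sum_{u\in A\setminus\{v\}}J^\sigma_{uv}=\frac{\sqrt n}2\big(x_v(\sigma)+x_v(\tau)\big)\ge\frac{\sqrt n}4.\]
Hence the signs inside $A$ sum to at least $|A|\sqrt n/8$, which has probability at most $e^{-n/64}$ by Hoeffding's inequality. This event is independent of the event $\mc O$ that the constraints of $\sigma$ hold outside $A$. Harris's inequality gives $\P[\mc E_{\sigma,U}]\ge4^{-|A|}\P[\mc O]$. So each term is at most $4^{|A|}e^{-n/64}$, and the sum over $A$ is exponentially small when $\delta_0$ is small.
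\end{proof}

\section{Moment Computations}\label{sec:moments}

Passing to subsequences, we assume that $h$ converges and that $\iota$ is constant. By Poisson summation, for $s$ bounded below, the sum of $\Delta\phi_s$ over any coset of $\Delta\mathbb Z$ is $1+O(e^{-\Omega(n)})$.

\subsection{The first moment}
\begin{proof}[Proof of Lemma~\ref{lem:first}]
By \eqref{eq:field}, $f_v(\sigma)\ge H$ means that $x_v\in h_v+\Delta(\frac12+\mathbb Z_{\ge0})$, where $h_v=h-\iota\sigma_v/\sqrt n$. Apply Lemma~\ref{lem:llt} to $K_n$ with the signs $J^\sigma$. Here $Q=(1-2/n)I+\one\one^{\mathsf T}/n$, so
\begin{equation}\label{eq:mixture}
\nu(x)=2\int\phi_{1/n}(\alpha)\prod_v\Delta\phi_{1-2/n}(x_v-\alpha)\,d\alpha.
\end{equation}
Let $\psi_v(\alpha)$ be the sum of the $v$th factor over the allowed values of $x_v$. For $|\alpha|\le3$ write $y=\alpha-h$ and $r=\phi(y)/\Phi(y)$. The Euler--Maclaurin formula gives
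\begin{equation}\label{eq:psi}
\log\psi_v=\log\Phi(y)+\frac{\iota\sigma_vr}{\sqrt n}+\frac1n\Big(\frac76yr-\frac\iota2r(y+r)\Big)+O(n^{-3/2}).
\end{equation}
Here $yr/n$ comes from the variance and $yr/(6n)$ from the midpoint rule. The range $|\alpha|>3$ is negligible, and $\sum_v\sigma_v=\iota$. With $b=\frac76at-\iota m/2$, Laplace's method yields
\[\mc Z:=\int\phi_{1/n}(\alpha)\prod_v\psi_v(\alpha)\,d\alpha\sim2^{-n}e^{n\Sigma(h)}(1+m)^{-1/2}e^b.\]

Let $\tP$ be the law of $(\alpha,x)$ obtained by normalizing the integrand in \eqref{eq:mixture} on the allowed values. Under $\tP$ we have $\alpha\to a$ in probability, and the $x_v$ are independent given $\alpha$. Each $x_v-a$ converges, with all moments, to a standard Gaussian $\zeta$ conditioned on $\zeta>-t$. Note that $\E\zeta=a$ and $\operatorname{Var}\zeta=1-m$.

The signs $\chi_v=(-1)^{f_v-H}=(-1)^{\deg v-H}$ are functions of $x_v$, with conditional mean $(a+o(1))/\sqrt n$. So $N$ converges in law to $Z+a$. The condition $x\in\mc L$ prescribes $\prod_v\chi_v$. It has probability $1/2+o(1)$, even given all but one of the $\chi_v$, so it is asymptotically independent of $N$.

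The average of the $x_v$ tends to $2a$, which gives $\lambda_v=x_v-a+o(1)$ for bounded $x_v$. Thus the empirical moments of the $z_v$ converge to those of $\mathsf z=\zeta+iZ$. In terms of Hermite polynomials, $\E\mathsf z^j=\E\mathrm{He}_j(\zeta)=a\,\mathrm{He}_{j-1}(-t)$. For independent copies $\mathsf z_1,\mathsf z_2,\ldots$, we get, in probability,
\[R(x)\to R_1:=-\tfrac1{24}\E(\mathsf z_1+\mathsf z_2)^4=-\tfrac1{12}\big(at(3-t^2)+a^2(7t^2-4)\big).\]
Expanding around a cycle, with indices modulo $k$,
\[\E\prod_{j=1}^k(\mathsf z_j+\mathsf z_{j+1})=\operatorname{tr}\begin{pmatrix}a&1\\-at&a\end{pmatrix}^k=c_k.\]
So the average of $\E_\theta\prod_{uv\in\Gamma'}(z_u+z_v)$ over copies $\Gamma'$ of $\Gamma$ converges to $c_\Gamma$ in $L^2(\tP)$.

For a union of cycles $J_{\Gamma'}=J^\sigma_{\Gamma'}$, and there are $(1+o(1))n^{|\Gamma|}/\aut\Gamma$ copies. Since $e^R$ is bounded and $\|x\|_\infty\le\log n$ whp under $\tP$, Lemma~\ref{lem:llt} gives
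\[\E[\one_{\mc E'_\sigma}g(N)S_\Gamma]=\mc Ze^{R_1}\Big(\E g(Z+a)\frac{c_\Gamma}{\aut\Gamma}+o(1)\Big).\]
There are $(1+o(1))2^{n+\iota-1}\sqrt{2/(\pi n)}$ equipartitions. Together with Lemma~\ref{lem:atyp}, this proves the formulas for $\mu$, $\E X'$, and $\E[X'g(N)S_\Gamma]$.

Given $\mc E'_\sigma$, the law of $x$ has bounded density with respect to $\tP$. Under $\tP$ each vertex has $f_v=H$ with conditional probability $(2a+o(1))/\sqrt n$, so whp there are $\Omega(\sqrt n)$ such vertices. Finally, lowering the threshold at $v$ multiplies $\psi_v$ by $1+O(n^{-1/2})$ for $|\alpha|\le3$. With Lemma~\ref{lem:atyp} this gives the bound on $\P[\mc E_{\sigma,U}]$.
\end{proof}

\subsection{The second moment}
Let $\Phi_q(x)$ be the probability that two standard Gaussians with correlation $q$ are both at most $x$. This function is log-concave by Pr\'ekopa's theorem. Put $\beta_\pm=(1\pm q)/2$ and define
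\begin{align*}
I(q)&=\beta_+\log(1+q)+\beta_-\log(1-q),\\
B_h(q)&=\max_\alpha\big(\beta_+\log\Phi_q(\alpha-h)-\alpha^2/2\big),\\
F_h(q)&=2\log2-I(q)+B_h(q)+B_h(-q).
\end{align*}
Note that $F_h(0)=2\Sigma(h)$. The following is proved in Appendix~\ref{app}, and fixes our choice of $\eps_0$.

\begin{proposition}\label{prop:overlap}
For every $\delta_0>0$ there are $\eps_0,c>0$ such that $F_h(q)\le2\Sigma(h)-cq^2$ whenever $|h-h_*|\le\eps_0$ and $|q|\le1-\delta_0$. Moreover,
\[F_h''(0)=-\frac{(1-m)((1+m)^2-4a^2)}{1+m}.\]
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
By Lemma~\ref{lem:atyp} it suffices to consider pairs with $|q|\le1-\delta_0$.

\emph{Step 1: three independent degree sequences.}
Let $A_\pm=\{v:\sigma_v\tau_v=\pm1\}$, so that $|A_\pm|=\beta_\pm n$. Write $x_v(\sigma)=y_v+w_v$ and $x_v(\tau)=y_v-w_v$. Then $\sqrt n\,y_v$ is the sum of the signs $J^\sigma$ from $v$ to its own class, and $\sqrt n\,w_v$ is the sum to the other class. Thus $y|_{A_+}$, $y|_{A_-}$, and $w$ are independent. On $\mc E'_\sigma\cap\mc E'_\tau$ all their coordinates are bounded by $\log n$, so Lemma~\ref{lem:llt} applies to each.

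For $y|_{A_\pm}$ we have the analogue of \eqref{eq:mixture}, with variance $\beta_\pm-2/n$ and a variable $\alpha_\pm$. For $w$, put $Y_\pm=n^{-1/2}\sum_{v\in A_\pm}w_v$. Decomposing $w$ into its means on the two classes and their orthogonal complement gives
\[\nu(w)=\frac{\one_{Y_+=Y_-}}{\varpi(Y_+)}\prod_{v\in A_+}\Delta\phi_{\beta_-}(w_v)\prod_{v\in A_-}\Delta\phi_{\beta_+}(w_v),\qquad\varpi=\frac2n\phi_{\beta_+\beta_-}.\]
For $v\in A_\pm$, give $(y_v,w_v)$ the weight $\Delta^2\phi_{\beta_\pm-2/n}(y_v-\alpha_\pm)\phi_{\beta_\mp}(w_v)$. Let $\Psi_v$ be the total weight of the lattice points with $f_v(\sigma),f_v(\tau)\ge H$. In this proof $\tP$ is the product of the resulting normalized laws, for fixed $\alpha_\pm$. Then
\begin{equation}\label{eq:pair}
\P[\mc E'_\sigma\cap\mc E'_\tau]\sim\iint\phi_{1/n}(\alpha_+)\phi_{1/n}(\alpha_-)\,\Theta\prod_v\Psi_v\;d\alpha_+d\alpha_-,\qquad\Theta=\tE\Big[4\one_{\mc A}e^R\frac{\one_{Y_+=Y_-}}{\varpi(Y_+)}\Big].
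\end{equation}
Here $R\le O(1)$ is the sum of the three corrections. The event $\mc A$ imposes the truncation at $\log n$ and the two parity conditions on $y|_{A_\pm}$. Call the region $|q|,|\alpha_\pm-a|\le n^{-1/3}$ the \emph{window}.

\emph{Step 2: the product.}
The weight at $v\in A_\pm$ comes from a Gaussian pair $(x_v(\sigma),x_v(\tau))$ with means $\alpha_\pm$, variances $1-2/n$, and covariance $\pm q-2/n$. The lattice consists of the points with $f_v(\sigma)\equiv f_v(\tau)\pmod2$. Therefore $\Psi_v$ is the midpoint sum of the Gaussian density over a quadrant with mesh $\Delta$, each term multiplied by $1+(-1)^{f_v(\sigma)+f_v(\tau)}$. The alternating part equals $\Delta^2/4$ times the density at the corner, up to $O(\Delta^3)$. For $|\alpha_\pm|\le3$, Euler--Maclaurin gives
\[\log\Psi_v=\log\Phi_{\pm q}(\alpha_\pm-h)+\frac{\iota(\sigma_v+\tau_v)b_1^\pm}{\sqrt n}+\frac{b_2^\pm}n+O(n^{-3/2}),\]
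where $b_1^\pm,b_2^\pm$ are continuous in $(q,\alpha_\pm,h)$. The sum of $\sigma_v+\tau_v$ over each class is $O(1)$, so the $b_1^\pm$ terms contribute $o(1)$ in total.

At $q=0$ and $\alpha_\pm=a$ we have $b_2^\pm=2b-2a^2+a^2$. The three terms come from two copies of \eqref{eq:psi}, from the covariance $-2/n$, and from the corner. Hence
\begin{equation}\label{eq:product}
\prod_v\Psi_v\asymp\Phi_q(\alpha_+-h)^{\beta_+n}\Phi_{-q}(\alpha_--h)^{\beta_-n},
\end{equation}
and in the window the ratio of the two sides tends to $e^{2b-a^2}$.

\emph{Step 3: the factor $\Theta$.}
We claim that $\Theta=O(n)$ everywhere, and that in the window
\begin{equation}\label{eq:theta}
\Theta\le(1+o(1))(1-m^2)^{-1/2}\exp(2R_1-c_2^2/4).
\end{equation}
For $v\in A_+$ the constraint is $y_v>h_v+|w_v|$. So the law of $w_v$ is a symmetric lattice Gaussian times a nonincreasing function of $|w_v|$. By Chebyshev's association inequality, this factor can only decrease $\tE\cosh(sw_v)$. Thus $\tE e^{sY_+}\le2e^{\beta_+\beta_-s^2/2}$ for all real $s$. Put $\Xi(Y)=\tP[Y_+=Y]/\varpi(Y)$. Tilting with $s=Y/(\beta_+\beta_-)$ gives
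\begin{equation}\label{eq:tilt}
\Xi(Y)\lesssim n\,\tP_s[Y_+=Y],
\end{equation}
where $\tP_s$ is $\tP$ tilted by $e^{sY_+}$. As $Y_\pm$ are independent, $\Theta\lesssim\tE\,\Xi(Y_-)\lesssim n$.

In the window each $w_v$ converges in law to $(\zeta-\zeta')/2$, where $\zeta'$ is an independent copy of $\zeta$, and is uniformly subgaussian. Its probability mass function has total variation $O(\Delta)$. Summation by parts shows that its characteristic function is $O(1/|\omega|)$ for $|\omega|\le\pi/\Delta$. All this also holds under $\tP_s$ for $|s|=O(\log n)$. The usual Fourier proof of the local central limit theorem therefore gives, uniformly on the lattice of $Y_+$,
\[\tP[Y_+=Y]=\frac2n\big(\phi_{(1-m)/4}(Y)+o(1)\big),\qquad\tP_s[Y_+=Y]=O(1/n).\]
By \eqref{eq:tilt}, $\Xi(Y)=O(1)$ for $|Y|\le\log n$.

On $A_-$ the two values of $\sigma_v$ occur equally often and give mirror-image laws for $w_v$. So $Y_-$ is centered, subgaussian, and asymptotically $\mc N(0,(1-m)/4)$. The range $|Y_-|>\log n$ contributes $o(1)$, and bounded convergence gives
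\[\tE\,\Xi(Y_-)\to\int\frac{\phi_{(1-m)/4}^2}{\phi_{1/4}}=(1-m^2)^{-1/2}.\]

For $|Y_+|\le\log n$ we have $1/\varpi(Y_+)=e^{O(\log^2n)}$. Apply Hoeffding's inequality to the truncated coordinates. It shows that we may replace their first four empirical moments on each class by the limiting values, discarding an event of probability $\exp(-n^{\Omega(1)})$. The variables $z_v$ of Lemma~\ref{lem:llt} then have the limiting moments of $\mathsf z+\mathsf z'$ for $y$, and of $\mathsf z-\mathsf z'$ for $w$, with $\mathsf z'$ an independent copy of $\mathsf z$. Each kind accounts for about $n^2/4$ edges. Writing $\mathsf s=\mathsf z_1+\mathsf z_2$ and $\mathsf s'$ for an independent copy, and using $\E\mathsf s^2=c_2$, we obtain
\[R\to-\tfrac1{48}\big(\E(\mathsf s+\mathsf s')^4+\E(\mathsf s-\mathsf s')^4\big)=2R_1-c_2^2/4.\]
After replacing $R$ by this limit, drop the truncation on $y$. Given $w$ with $\|w\|_\infty\le\log n$, the $y_v$ are independent with asymptotically uniform parities. So the two parity conditions have probability $1/4+o(1)$, which proves \eqref{eq:theta}.

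\emph{Step 4: summing over the overlap.}
By Stirling's formula, the proportion of $\tau\in\Omega$ at overlap $q$ is at most $n^{O(1)}e^{-nI(q)}$. For $|q|\le n^{-1/3}$ it is $(1+o(1))\frac4n\sqrt{n/(2\pi)}\,e^{-nI(q)}$, and the possible values of $q$ are $4/n$ apart. The range $\max|\alpha_\pm|>3$ is negligible in \eqref{eq:pair}. Elsewhere the exponential rate is $1$-strongly concave in $\alpha_\pm$, with maximum $F_h(q)-2\log2$ attained at $\alpha_\pm=a+O(|q|)$. By Proposition~\ref{prop:overlap}, the complement of the window contributes a relative amount $\exp(-\Omega(n^{1/3}))$.

In the window we use Laplace's method. The two integrals give $(1+m)^{-1}$ and the sum over $q$ gives $|F_h''(0)|^{-1/2}$. Divide by $\P[\mc E_\sigma]^2\sim\mc Z^2e^{2R_1}$ and use \eqref{eq:product} and \eqref{eq:theta}. The average over $\tau$ of the resulting ratio is at most
\[(1+o(1))\big(|F_h''(0)|(1-m^2)\big)^{-1/2}e^{-a^2-c_2^2/4}=(1+o(1))e^{\varsigma^2}.\]
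This proves the first assertion.

\emph{Step 5: marked vertices.}
For \eqref{eq:marked}, lowering both thresholds on $U$ multiplies $\prod_v\Psi_v$ by $O_K(1)$. It preserves the symmetry on $A_+$ and moves $\tE Y_-$ by $o(1)$. Each marked condition confines a friendliness to at most two values, so together they multiply $\prod_v\Psi_v$ by $O(1/n)$. This also holds when $v=v'$.

To bound $\Theta$, condition on the coordinates at $v$ and $v'$. On $\mc A$ they shift $Y_\pm$ by $O(n^{-1/2}\log n)$, which multiplies the bound \eqref{eq:tilt} by $\exp(O(|Y|n^{-1/2}\log n))$. Since $|Y_\pm|\le\sqrt n\log n$ on $\mc A$, we get $\Theta\le e^{O(\log^2n)}$ everywhere. In the window, the subgaussian tail of $Y_-$ gives $\Theta=O(1)$. Step 4 now yields \eqref{eq:marked}.
\end{proof}

\appendix
\section{The Overlap Inequality}\label{app}

We prove Proposition~\ref{prop:overlap}. With $y_q=\sqrt{(1-q)/(1+q)}$, we use the classical identities
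\begin{equation}\label{eq:plackett}
\partial_q\Phi_q(x)=\frac{e^{-x^2/(1+q)}}{2\pi\sqrt{1-q^2}},\qquad\Phi_q'(x)=2\phi(x)\Phi(xy_q).
\end{equation}

\subsection{Reduction to the critical point}
By \eqref{eq:plackett}, with $r=\phi(x)/\Phi(x)$,
\[\log\Phi_q(x)=2\log\Phi(x)+qr^2+\tfrac12q^2(x^2r^2-r^4)+O(q^3).\]
At $\alpha=a+\epsilon$, the quadratic part in $(q,\epsilon)$ of the function maximized in $B_h(q)$ is therefore
\[q^2\Big(\frac{a^2}2+\frac{m(m-2a^2)}4\Big)+a(1-m)q\epsilon-\frac{1+m}2\epsilon^2.\]
Maximizing over $\epsilon$ and using $I(q)=q^2/2+O(q^4)$ gives the formula for $F_h''(0)$.

By strong concavity and the implicit function theorem, $F_h(q)$ is smooth in $(h,q)$. It is also even in $q$, so $(F_h(q)-2\Sigma(h))/q^2$ extends continuously to $q=0$. By compactness it suffices to show, at $h=h_*$, that
\begin{equation}\label{eq:goal}
F_h(q)\le-0.004q^2\ \ (0\le q\le3/4),\qquad F_h(q)<0\ \ (3/4\le q<1).
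\end{equation}

From now on $h=h_*$, so $\log(2\Phi(t))=a^2/2$ with $a=\phi(t)/\Phi(t)$. As functions of $t$, the left side increases and the right side decreases. To five places, $(\Phi,\phi)$ is $(0.60949,0.38382)$ at $0.278$ and $(0.60988,0.38371)$ at $0.279$. The two sides are $0.1980<0.1983$ at the first point and $0.1987>0.1979$ at the second. Hence
\[0.278<t<0.279,\qquad0.629<a<0.630,\qquad0.609<\Phi(t)<0.610,\qquad h>0.35.\]

Bounding $\log\Phi_q$ by its tangent line at a point $x$ gives
\begin{equation}\label{eq:tangent}
B_h(q)\le\beta_+\log\Phi_q(x)-(x+h)\lambda+\lambda^2/2,\qquad\lambda=\beta_+\Phi_q'(x)/\Phi_q(x).
\end{equation}
Define
\[\rho(q)=\frac{\Phi_q(t)}{\Phi(t)^2}=1+a^2\int_0^q\frac{e^{t^2s/(1+s)}}{\sqrt{1-s^2}}\,ds,\qquad\ell(q)=\frac{(1+q)\Phi(ty_q)/\Phi(t)}{\rho(q)}.\]
At $x=t$ we have $\lambda=a\ell(q)$. Since $a^2/2<0.2$, \eqref{eq:tangent} yields
\begin{equation}\label{eq:tangent2}
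B_h(q)\le\beta_+\log\Phi_q(t)-a^2/2+0.2(\ell(q)-1)^2.
\end{equation}

\subsection{Overlaps at most \texorpdfstring{$3/4$}{3/4}}
Applying \eqref{eq:tangent2} to $\pm q$ gives
\begin{equation}\label{eq:small}
F_h(q)\le\beta_+\log\frac{\rho(q)}{1+q}+\beta_-\log\frac{\rho(-q)}{1-q}+0.2\big((\ell(q)-1)^2+(\ell(-q)-1)^2\big).
\end{equation}
Write $\rho(\pm q)=1+\rho_0\pm\rho_1$. For $0\le s\le3/4$ put $u=t^2s/(1+s)$ and $v=t^2s/(1-s)$. Then
\[0\le e^u-e^{-v}\le1.02(u+v),\qquad e^u+e^{-v}\le\frac1{1-u}+\frac1{1+v}\le2.\]
Integrating these, we obtain
\[0\le\rho_0\le1.02a^2t^2\big((1-q^2)^{-1/2}-1\big)\le0.03q^2,\qquad\rho_1\le a^2\arcsin q\le\kappa:=0.4q(1+q^2/4).\]
The two logarithmic terms in \eqref{eq:small} sum to
\[\log(1+\rho_0)-\int_{\rho_1/(1+\rho_0)}^q\frac{q-s}{1-s^2}\,ds.\]
Restrict the integral to $[\kappa,q]$. There the weight $q-s$ has barycenter $(q+2\kappa)/3\ge0.6q$. By Jensen's inequality the integral is at least
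\[\frac{(q-\kappa)^2}{2(1-0.36q^2)}=0.18q^2\,\frac{(1-q^2/6)^2}{1-0.36q^2}\ge0.18q^2.\]
So these two terms contribute at most $-0.15q^2$.

We next bound $\ell(q)$. Concavity of $\Phi$ on $[0,t]$ gives
\[at(1-y_q)\le1-\frac{\Phi(ty_q)}{\Phi(t)}\le\Big(1-\frac1{2\Phi(t)}\Big)(1-y_q).\]
Also $(1+q)(1-y_q)\in[q,2q]$. So the numerator of $\ell(q)$ lies in $[1+0.62q,1+0.826q]$, while $\rho(q)\in[1+0.395q,1+0.48q]$.

For $\ell(-q)$ we have $1\le y_{-q}\le\sqrt7$, and the mean value theorem gives
\[e^{-3t^2}at(y_{-q}-1)\le\frac{\Phi(ty_{-q})}{\Phi(t)}-1\le at(y_{-q}-1).\]
Also $(1-q)(y_{-q}-1)\in[q/2,q]$. So the numerator of $\ell(-q)$ lies in $[1-0.932q,1-0.82q]$. Moreover $\rho(-q)\in[1-0.46q,1-0.37q]$, where the upper bound uses
\[e^{-v}(1-s^2)^{-1/2}\ge e^{s^2/2-4t^2s}\ge e^{-8t^4}\ge0.95.\]
Altogether,
\[0\le\ell(q)-1\le\frac{0.44q}{1+0.39q},\qquad0\le1-\ell(-q)\le\frac{0.562q}{1-0.37q}.\]
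The function $0.44^2(1+0.39q)^{-2}+0.562^2(1-0.37q)^{-2}$ is convex, and is less than $0.73$ at $q=0$ and at $q=3/4$. Thus \eqref{eq:small} gives $F_h(q)\le(-0.15+0.146)q^2$, the first part of \eqref{eq:goal}.

\subsection{Overlaps at least \texorpdfstring{$3/4$}{3/4}}
Write $q=\cos2\theta$ and $s=\sin\theta$. Then $\beta_-=s^2$, $0<s\le8^{-1/2}$, and $s\le\theta\le1.023s$. Integrating \eqref{eq:plackett} from $q=1$ gives $\Phi_q(t)=\Phi(t)(1-\gamma\theta)$, where
\[\gamma=a\sqrt{2/\pi}\cdot\frac1\theta\int_0^\theta e^{-t^2\tan^2\vartheta/2}\,d\vartheta\in[0.49,0.51].\]
Hence $\ell(q)=2\cos^2\theta\,\Phi(t\tan\theta)/(1-\gamma\theta)$. The numerator lies in $[1-s^2,1-s^2+0.23s]$ and the denominator in $[1-0.53s,1-0.49s]$. So $0\le\ell(q)-1\le0.76s$, and \eqref{eq:tangent2} gives
\[\log2+B_h(q)\le-s^2\log\Phi(t)-\tfrac78\cdot0.49s+0.12s^2\le0.62s^2-0.428s.\]

For $-q$ we use \eqref{eq:tangent} at $x=0$. Here $\Phi_{-q}(0)=\theta/\pi$ and $\lambda=\sqrt{\pi/2}\,s^2/\theta\in[1.22s,1.254s]$. Thus
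\[B_h(-q)\le s^2(\log s-1.12)-0.427s+0.79s^2.\]
Finally, $\log2-I(q)\le-2s^2\log s+s^2$. Adding the three bounds and using $-s\log s\le1/e$,
\[F_h(q)\le s(-s\log s+1.29s-0.855)\le s(0.368+0.457-0.855)<0.\]
This completes the proof of \eqref{eq:goal} and of Proposition~\ref{prop:overlap}.\qed

\end{document}
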